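\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\aj}{aj}
\DeclareMathOperator{\GW}{GW}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\Mbar}{\overline{\mathcal M}}

\title[Descendant invariants of toric threefolds in all genera]{Descendant log Gromov--Witten invariants of toric threefolds in all genera}
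\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We express the descendant log Gromov--Witten invariants of a toric threefold, in every genus, as counts of tropical curves whose multiplicities are given by a finite combinatorial recursion. Superabundant curves are included. After an explicit universal change of the descendant insertions, the sum over all genera is a power of $u$ times a Laurent polynomial in $e^{\sqrt{-1}u/2}$. In higher dimensions the same recursion reduces descendant vertices to primary ones.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mikhalkin \cite{Mi} showed that curves on toric surfaces can be counted tropically, and Nishinou and Siebert \cite{NS} did the same for rational curves in any dimension. Mandel and Ruddat \cite[Thm.~1.1]{MR} added $\psi$-classes and general incidence conditions. In positive genus their theorem computes one summand of the log Gromov--Witten invariant, the part carried by non-superabundant tropical curves. On a threefold the other summand can be the whole invariant. For toric threefolds we extend their theorem in three ways:
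\begin{itemize}
\item we compute the full invariant, for any genus, incidence conditions and $\psi$-conditions;
\item we determine all multiplicities combinatorially, so that no integral is left to evaluate;
\item we prove that the generating series over the genus is a polynomial in $u$ and $e^{\pm\sqrt{-1}u/2}$, and we identify its dependence on $u$.
\end{itemize}

The closest earlier results are the following. Parker \cite{Pa} computed the \emph{primary} invariants of toric threefolds in all genera, using exploded manifolds; see also Bousseau \cite{Bou}. Maulik and Ranganathan \cite{MaRa} proved the correspondence with stable pairs for toric threefold pairs, and Laurent polynomiality for the full boundary, again for primary insertions. Kennedy-Hunt, Shafi and Urundolil Kumaran \cite{KSU} treated descendants of points when the tropical curves are planar and rational, and found the multiplicities of Blechman and Shustin \cite{BS}. They pose the descendant theory of toric threefold pairs as a goal, with non-planar and higher-genus tropical curves as the missing cases. We settle both cases for the full toric boundary. For genus one see Cela--Koyama \cite{CK} and Koyama \cite{Ko}. Any single invariant can in principle be reduced to tautological integrals by \cite{RU,HMPPS}, but that procedure works one genus at a time.

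Several of our tools are borrowed. The weight of a superabundant curve is found by generically displacing its gluing conditions. This idea is Parker's \cite{Pa}; it is related to the fan displacement rule \cite{FS} and to Wu's splitting formula \cite{Wu}. We prove the algebraic version that we need. Relations among vertex weights coming from one-dimensional families appear in \cite{Pa,Bou} and, in rank one, in \cite{BSSZ}. The new points are a triangular structure which solves such relations for all descendant vertices and all genera at once, and the cancellation of the poles that this solution introduces.

As a first example, take lines in $\mathbb P^3$ with a $\psi^2$-condition at a point. No non-superabundant curve of positive genus contributes. We will find in \S\ref{sec:lines} that nevertheless
\begin{equation}\label{eq:lines}
\sum_{g\ge0}\langle[\mathrm{pt}]\psi^2\rangle^{\mathbb P^3(\log D)}_{g,\mathrm{line}}\;u^{2g}=\frac{5+\cos u}{6}.
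\end{equation}

\subsection{Statement of the main result}
Let $X$ be a smooth projective toric variety over $\CC$ with cocharacter lattice $N\cong\ZZ^n$ and toric boundary $D$. A \textbf{star} $\Delta$ is a finite family $(a_i)_{i\in I}$ of vectors in $N$, not all zero and with sum zero, together with an exponent $s_i\ge0$ for each $i$ in $I^\circ:=\{i: a_i=0\}$. The elements of $I^\circ$ are the \textbf{interior markings}, and $I^\partial:=I\setminus I^\circ$. A star is \textbf{collinear} if its vectors span a line, and \textbf{unmarked} if $I^\circ=\emptyset$. In genus $g$ we set
\[
\delta=|I|-3-\sum_{i\in I^\circ} s_i-(n-3)g .
\]

Suppose that $I^\circ\neq\emptyset$, which the dilaton equation allows, and that each nonzero $a_i$ lies on a ray of the fan, with divisor $D_i$. Take classes $\gamma_i\in A^*(X)$ for $i\in I^\circ$ and $\gamma_i\in A^*(D_i)$ for $i\in I^\partial$, with $\sum\codim\gamma_i=n+\delta$. As in \cite{MR}, let $\GW_g$ be the integral of $\prod\psi_i^{s_i}\prod\ev_i^*\gamma_i$ over the virtual class of genus $g$ stable log maps to $X(\log D)$ with contact orders $a_i$. Let $A_i$ be a general translate of a tropical cycle whose recession fan is the Minkowski weight of $\gamma_i$. For $i\in I^\partial$ we take its preimage in $N_\RR$.

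For $n=3$ the number $\delta$ does not depend on $g$, and we form
\[
Z=\sum_{g\ge0}\GW_g\,u^{2g-2+|I|}.
\]
In \S\ref{sec:trop} we define \emph{admissible} tropical curves. Given a series $W(\Delta)$ for each star with $\delta=0$, we attach to an admissible curve a weight $W(\Gamma)$ and a multiplicity $\Mult(\Gamma)$. Both are explicit polynomials in the $W(\Delta)$. If $\delta=1$, an admissible curve is unique in its type up to translation and scaling. We then scale its vector of edge lengths to be primitive integral, and write $h_i\in N$ for the starting point of leg $i$. Put $[w]=\frac2w\sin\frac{wu}2$ and $[0]=u$.

\begin{thm}\label{thm:main}
Let $n=3$. There is a unique system of series $W(\Delta)\in\QQ[[u]]$, indexed by the stars with $\delta=0$, with the following properties.
\begin{itemize}
\item[(W1)] If $\Delta=(a_1,a_2,a_3)$ is unmarked, then $W(\Delta)=[\,|a_1\wedge a_2|\,]$.
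\item[(W2)] If $\Delta$ is collinear, then $W(\Delta)=u^{|I|-2}\,(|I|-3)!/\prod s_i!$.
\item[(W3)] For every star with $\delta=1$, all $x\in I^\circ$ and $y\in I^\partial$, and every $m\in M_\QQ$ with $m(a_y)=0$,
\[
\sum_{\Gamma\ \mathrm{admissible}}\frac{W(\Gamma)}{|\Aut\Gamma|}\;m(h_y-h_x)=0 .
\]
\end{itemize}
Each $W(\Delta)$ is obtained in finitely many steps from the recursion \eqref{eq:rec}. For all insertions,
\[
Z=\sum_\Gamma\Mult(\Gamma),
\]
where $\Gamma$ runs over the finitely many admissible curves of degree $\Delta$ that match $(A_i)_{i\in I}$.
\end{thm}
\begin{proof}
Combine Lemma~\ref{lem:initial}, Theorem~\ref{thm:corr} and Propositions~\ref{prop:bal} and~\ref{prop:rec}.
\end{proof}

For a set partition $\pi$ of $I^\circ$, let $\Delta_\pi$ be the star in which each block $B$ is replaced by one marking with exponent $s_B=1+\sum_{i\in B}(s_i-1)$. Let $\gamma_\pi$ assign the class $\prod_{i\in B}\gamma_i$ to this marking. We only use partitions with all $s_B\ge0$. Define $\widehat Z$ by induction on $|I^\circ|$ through
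\begin{equation}\label{eq:hat}
Z(\Delta,\gamma)=\sum_\pi c_\pi\,\widehat Z(\Delta_\pi,\gamma_\pi),\qquad
c_\pi=\prod_{B\in\pi}u^{|B|-1}\,\frac{(\sum_{i\in B}s_i)!}{\prod_{i\in B}s_i!}.
\end{equation}
The shape of this substitution is suggested by the descendant correspondence of Pandharipande and Pixton \cite{PP}. If all interior insertions have codimension at least two, then $\widehat Z=Z$.

\begin{thm}\label{thm:poly}
Let $n=3$ and $q=e^{\sqrt{-1}u}$. For all insertions,
\[
\widehat Z\ \in\ u^{\sum_{i\in I^\circ}(s_i+1)}\cdot\QQ(\sqrt{-1})[q^{1/2},q^{-1/2}].
\]
In particular $Z$ is a polynomial in $u$ and $q^{\pm1/2}$.
\end{thm}

This is proved in \S\ref{sec:vertex}. In \S\ref{sec:other} we treat other dimensions. The method determines all multiplicities for $n=2$ from Hodge integrals, and all multiplicities for $g\le1$ and $n\ge3$. For $n\ge4$ and $g\ge2$ it reduces them to the weights of unmarked vertices, for which we do not have a tropical formula.

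\subsection{Notation}
We write $M$ for the dual of $N$ and $T=N\otimes\Gm$. The symbol $|a\wedge b|$ is the divisibility of $a\wedge b$ in $\bigwedge^2N$, taken to be $0$ if $a\wedge b=0$. Chow groups have rational coefficients. Edges are always compact, and a flag is a half-edge or a leg.

\section{Tropical curves}\label{sec:trop}

A \textbf{type} of genus $g$ and degree $\Delta$ is a connected stable graph $\Gamma$ of genus $g$, with vertex genera $g_V$, edge set $E$ and legs labelled by $I$, together with a slope $a_f\in N$ for each flag $f$. Leg $i$ has slope $a_i$, the two flags of an edge have opposite slopes, and the slopes at each vertex sum to zero.

Let $\Lambda_\Gamma\subset\ZZ^E$ be the kernel of the map $\ZZ^E\to H^1(\Gamma,N)$ that sends $\ell$ to the class of the cochain $e=(f,f')\mapsto\ell_ea_f$. Let $\sigma_\Gamma=\Lambda_{\Gamma,\RR}\cap\RR^E_{\ge0}$. We require $\sigma_\Gamma$ to contain a point with all coordinates positive. Any $\ell\in\Lambda_{\Gamma,\RR}$ determines positions $h_V\in N_\RR$ of the vertices up to a common translation. We write $h_f$ for the position of the vertex carrying the flag $f$. A \textbf{tropical curve} is a type together with a positive $\ell$ and a choice of positions. Automorphisms of a type fix the legs and preserve slopes and genera.

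If no edge has slope zero, the flags at a vertex $V$ form a star $\Delta_V$. We write $\delta_V$ for its invariant $\delta$ in genus $g_V$. Counting flags gives
\begin{equation}\label{eq:rank}
|E|-\delta+\sum_V\delta_V=n\,b_1(\Gamma).
\end{equation}

\begin{dfn}\label{dfn:adm}
A type, or a curve of that type, is \textbf{admissible} if
\begin{enumerate}
\item $\dim\sigma_\Gamma=\delta$;
\item no edge has slope zero, and no vertex is both collinear and unmarked;
\item $\delta_V\ge0$ for every vertex $V$.
\end{enumerate}
\end{dfn}

\begin{obs}\label{obs:slide}
If a type has an edge and violates (2), then for some nonzero $\ell\in\Lambda_\Gamma$ the positions can be chosen with $h_i\in\RR a_i$ for all $i\in I$.
\end{obs}
Indeed, one changes the length of an edge of slope zero. If there is no such edge, one slides the collinear vertex along its line.

\begin{lem}\label{lem:size}
Let $a\mapsto\bar a$ be a linear map from $N_\RR$ to a Euclidean space, and define the size of a star by $\|\Delta\|=\sum_i\|\bar a_i\|$. Let $V$ be a vertex of a tropical curve of degree $\Delta$, translated so that $h_V=0$. Then $\|\Delta_V\|\le\|\Delta\|$. If equality holds, then every edge and leg projects into a closed ray issuing from $0$, and every vertex $V'\ne V$ with $\bar h_{V'}=0$ has $\|\Delta_{V'}\|=0$.
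\end{lem}
\begin{proof}
Add up the outgoing derivatives of the function $\|\bar h\|$ over all flags. By balancing, a vertex $V'$ contributes $0$ if $\bar h_{V'}\neq0$. It contributes $\|\Delta_{V'}\|$ otherwise. On the other hand, the function is convex along edges and legs. So the two flags of an edge contribute at most $0$, and leg $i$ contributes at most $\|\bar a_i\|$. In both cases equality means that the function is affine there, so that the projection lies in a ray from $0$.
\end{proof}

In particular, all slopes of a tropical curve lie in the span of its degree.

\begin{lem}\label{lem:finite}
Measure sizes with a Euclidean norm on $N_\RR$.
\begin{enumerate}
\item If an admissible type has an edge, then each $\Delta_V$ has either smaller size than $\Delta$, or the same size and fewer interior markings.
\item After forgetting the vertex genera, there are finitely many admissible types of degree $\Delta$ in all genera together.
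\end{enumerate}
\end{lem}
\begin{proof}
(1) An edge of nonzero slope joins distinct vertices. If $\|\Delta_V\|=\|\Delta\|$, then the other vertices are collinear by Lemma~\ref{lem:size}, so they carry interior markings.

(2) By Lemma~\ref{lem:size}, only finitely many stars occur at vertices. It remains to bound the number of vertices. At most $|I^\circ|$ of them are collinear. Choose a projection $N\to\ZZ^2$ under which the possible non-collinear stars stay non-collinear. The image of the curve is a plane tropical curve whose Newton polygon depends only on $\Delta$. Each non-collinear vertex gives a lattice polygon of area at least $\frac12$. The Minkowski sum of the polygons over one point is a summand of the dual cell of that point. Area is superadditive under Minkowski sums, so the number of these vertices is bounded.
\end{proof}

\subsection{Weights and multiplicities}\label{sec:weights}
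Suppose that we are given numbers $\langle\Delta\rangle_g$ for all stable pairs $(g,\Delta)$ with $\delta=0$. These are the weights of the types without edges.

Let $\Gamma$ be admissible with at least one edge. Choose a type $\Gamma_V$ of genus $g_V$ and degree $\Delta_V$ with $\dim\sigma_{\Gamma_V}=\delta_V$ for each vertex $V$. The flags of $\Gamma$ are the legs of the $\Gamma_V$. Define
\begin{equation}\label{eq:Phi}
\Phi\colon(\ZZ^E/\Lambda_\Gamma)\oplus\bigoplus_V\Lambda_{\Gamma_V}\longrightarrow H^1(\Gamma,N)
\quad\text{by the cochain}\quad e=(f,f')\mapsto\ell_ea_f+h_f-h_{f'},
\end{equation}
where the positions $h_f$ are computed in the $\Gamma_V$. Translating one $\Gamma_V$ changes this cochain by a coboundary. Source and target have equal rank by \eqref{eq:rank}. Fix a general $\epsilon\in H^1(\Gamma,N_\RR)$ and set
\begin{equation}\label{eq:weight}
\omega(\Gamma)=\sum_{(\Gamma_V)}|\det\Phi|\prod_V\frac{\omega(\Gamma_V)}{|\Aut\Gamma_V|}.
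\end{equation}
The sum is over the tuples of admissible types with $\epsilon\in\Phi\big((\RR^E/\Lambda_{\Gamma,\RR})\times\prod_V\sigma_{\Gamma_V}\big)$.

By Lemma~\ref{lem:finite}, iterating \eqref{eq:weight} ends in a finite sum. We call a complete sequence of choices with nonzero determinants a \textbf{resolution} of $\Gamma$. It contributes a rational multiple of the product of the weights of its \textbf{final vertices}, which all have $\delta=0$. If $\Gamma$ is a tree, then all $\delta_V$ vanish by \eqref{eq:rank}, and $\omega(\Gamma)=\prod_V\langle\Delta_V\rangle_{g_V}$.

A tropical curve \textbf{matches} $(A_i)$ if $h_i\in A_i$ for all $i$. If the curve is admissible, then by generality $h_i$ lies in the interior of a maximal cell of $A_i$. Let $\mu_i$ be the weight of this cell and $L_i\subset N$ its tangent lattice. Define
\begin{equation}\label{eq:mult}
\Mult(\Gamma)=\frac{\omega(\Gamma)}{|\Aut\Gamma|}\cdot\Big|\det\Big(N\oplus\Lambda_\Gamma\xrightarrow{(h_i)}\bigoplus_iN/L_i\Big)\Big|\cdot\prod_i\mu_i ,
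\end{equation}
where the summand $N$ records the position of one vertex.

When $n=3$, neither admissibility nor the determinants depend on the vertex genera. \emph{For threefolds we therefore forget the vertex genera.} We use
\begin{equation}\label{eq:W}
W(\Delta)=\sum_{g\ge0}\langle\Delta\rangle_g\,u^{2g-2+|I|}
\end{equation}
as vertex weights, and define $W(\Gamma)$ and $\Mult(\Gamma)$ by \eqref{eq:weight} and \eqref{eq:mult} with $W$ in place of $\omega$. The exponent $2g-2+|I|$ is additive over vertices. So $W(\Gamma)/|\Aut\Gamma|$ is the sum of $u^{2g-2+|I|}\omega(\Gamma')/|\Aut\Gamma'|$ over the types $\Gamma'$ obtained by assigning genera to the vertices of $\Gamma$. By Lemma~\ref{lem:finite} there are still only finitely many resolutions.

\section{Descendant log Gromov--Witten invariants}

\subsection{The moduli space}
We recall the resolution of the Abel--Jacobi section due to Holmes \cite{Ho} and Marcus--Wise \cite{MW}. Let $J\to\Mbar_{g,I}$ parametrize $T$-torsors of multidegree zero. Let $\fM$ be the stack of fine saturated stable log curves with a balanced piecewise linear function $\alpha$ to $N$, taken up to translation, with slope $a_i$ on leg $i$.

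The stack $\fM$ is log \'etale over $\Mbar_{g,I}$. It is the open substack of a toroidal modification given by the cones $\sigma_\Gamma$ with lattices $\Lambda_\Gamma$. We write $\cS_\Gamma$ for the closed stratum of a type $\Gamma$. The torsor $\mathcal O^*(\alpha)$ of lifts of $\alpha$ to the log structure defines a finite morphism
\[
\aj\colon\fM\to J .
\]
In rank one and before saturation, $\aj$ is a closed embedding \cite[Thm.~A]{MW}. Finiteness in general follows by taking fibre products.

Let $R\subset\fM$ be the preimage of the zero section $0$ of $J$. It is proper. Consider the bivariant class $\xi=\prod\psi_i^{s_i}\cdot0^!$ for $R\to\fM$, where the $\psi_i$ come from $\Mbar_{g,I}$. The cycle $\xi\cap[\fM]$ has dimension $\delta$. For $\delta=0$ we define
\[
\langle\Delta\rangle_g=\deg(\xi\cap[\fM]).
\]
From now on these are the numbers used in \S\ref{sec:weights}.

If $\Delta$ lies in a saturated sublattice $N'$ of corank $c$, then $\fM$ is the same for $N'$ and for $N$. The excess intersection formula gives
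\begin{equation}\label{eq:excess}
0_N^![\fM]=\big((-1)^g\lambda_g\big)^c\cap0^!_{N'}[\fM].
\end{equation}

\begin{lem}\label{lem:initial}
For $n=3$ the series \eqref{eq:W} satisfy (W1) and (W2). Adding an interior marking with exponent $1$ replaces $W(\Delta)$ by $u^2\frac{d}{du}W(\Delta)$.
\end{lem}
\begin{proof}
Mumford's relation gives $\lambda_g^2=0$ for $g>0$. By \eqref{eq:excess}, only genus zero contributes to a collinear star. The usual formula for $\psi$-integrals in genus zero then gives (W2).

A trivalent star lies in a plane. After multiplication by $\lambda_g$, the rank two cycle equals the product of two ordinary double ramification cycles \cite{HPS,KSU}. By \cite[Thm.~2.1]{BR}, the integral of $\lambda_g$ against this product on $\Mbar_{g,3}$ is $(w/2)^{2g}/(2g+1)!$, where $w=|a_1\wedge a_2|$. This gives (W1).

The cycle $\aj_*[\fM]$ is the closure of the Abel--Jacobi section over smooth curves. It is therefore compatible with flat pullback along the map forgetting an interior marking. The last claim is now the dilaton equation.
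\end{proof}

\subsection{The algebraic curve counts}
On $R$, the function $\alpha$ lifts to the log structure of the curve, uniquely up to translation. Suppose that $m_i\in M$ satisfy $m_i(a_i)=0$ and $\sum m_i=0$. Evaluating the lift at the markings gives a section of $\mathcal M_R^{\mathrm{gp}}$ lying over the piecewise linear function $\sum m_i(h_i)$.

Assume $I^\circ\ne\emptyset$ and put $L=\big(\bigoplus_iN/(N\cap\RR a_i)\big)/N$. A complete fan $\Sigma$ in $L_\RR$, with toric variety $Y_\Sigma$, induces a subdivision $\fM_\Sigma\to\fM$. The sections above give a morphism $\ev\colon R_\Sigma\to Y_\Sigma$ from the preimage of $R$.

We use two known results. The classes $\psi_i$ at interior markings are pulled back from $\Mbar_{g,I}$ \cite[Prop.~3.4]{MR}. The comparison of rigid and rubber targets \cite[Thm.~B]{RU} then says that, for fine enough $\Sigma$,
\begin{equation}\label{eq:RU}
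\GW_g=\deg\big(\ev^*\gamma_{\mathrm{rub}}\cap\xi\cap[\fM_\Sigma]\big).
\end{equation}
Here $\gamma_{\mathrm{rub}}$ is obtained by pulling $\prod\gamma_i$ back to a toric modification of $X^{I^\circ}\times\prod D_i$ and pushing forward along the quotient by $T$. Its Minkowski weight is the pushforward to $L_\RR$ of the product of the weights of the $\gamma_i$.

\section{Proof of the correspondence theorem}

We use the following lemma for incidence conditions, for gluing and for relations.

Let $\cX$ be a separated toroidal Deligne--Mumford stack of finite type, with cones $\sigma$ and closed strata $\cS_\sigma$. Let $R\subset\cX$ be a closed substack which is proper over $\CC$. Let $\xi$ be a bivariant class for $R\to\cX$ such that $\xi\cap[\cX]$ has dimension $\delta$. Let $\lambda$ be a map from the cones to $L_\RR$, for a lattice $L$, which is integral linear on each cone and is lifted over $R$ to a section of $L\otimes\mathcal M^{\mathrm{gp}}_R$. Choose a smooth complete fan $\Sigma$ in which every $\lambda(\sigma)$ is a union of cones. As above we obtain $\ev\colon R_\Sigma\to Y_\Sigma$.

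\begin{lem}\label{lem:trop}
The Minkowski weight of $\ev_*(\xi\cap[\cX_\Sigma])$ is
\[
\sum_{\dim\sigma=\delta}\deg(\xi\cap[\cS_\sigma])\,\lambda_*[\sigma].
\]
Here $\lambda_*[\sigma]$ is zero unless $\lambda$ is injective on $\sigma$. In that case it is $\lambda(\sigma)$, weighted by the index of the image lattice in its saturation.
\end{lem}
\begin{proof}
Let $\tau\in\Sigma$ have dimension $\delta$. Its weight is obtained by intersecting with the $\delta$ toric divisors given by its rays. On $R_\Sigma$, their line bundles are restrictions of those of the Cartier divisors on $\cX_\Sigma$ defined by the corresponding piecewise linear functions.

Every cone of $\cX_\Sigma$ maps onto a cone of $\Sigma$. So these Cartier divisors meet properly, along the strata $\cS_{\sigma'}$ with $\sigma'$ mapping bijectively to $\tau$. In a toric chart the intersection multiplicity is the lattice index. Let $\sigma$ be the smallest cone of $\cX$ containing $\sigma'$. Then $\cS_{\sigma'}\to\cS_\sigma$ is birational if $\dim\sigma=\delta$, and has positive-dimensional fibres otherwise. The claim follows because $\xi$ commutes with Chern classes and with proper pushforward.
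\end{proof}

\begin{prop}\label{prop:glue}
Let $\Gamma$ satisfy (1) and (2) of Definition~\ref{dfn:adm}. Then $|\Aut\Gamma|\cdot\deg(\xi\cap[\cS_\Gamma])$ equals $\omega(\Gamma)$ if $\Gamma$ is admissible, and $0$ otherwise. In particular $\omega(\Gamma)$ does not depend on the choices of $\epsilon$.
\end{prop}
\begin{proof}
We induct on $2g-2+|I|$. For a type without edges the claim is the definition. A subscript $V$ denotes the objects attached to $(g_V,\Delta_V)$, and $\mathbb T_f$ is the tangent line at the point $y_f$ given by a flag $f$.

\emph{The open stratum.} Consider the torus bundle $\prod_{e=(f,f')}(\mathbb T_f\otimes\mathbb T_{f'})^\times$ over $\prod_V\fM_V$, with coordinates $\theta_e$. Divide it by $\Lambda_\Gamma\otimes\Gm$, and compactify its fibres using a complete fan in $\RR^E/\Lambda_{\Gamma,\RR}$. The result is a toroidal stack $P$, proper over $\prod\fM_V$, with cones $\tau\times\prod\sigma_{\Gamma_V}$. Let $U$ be its interior.

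The open stratum of $\Gamma$ in $\fM$ is $[U/\Aut\Gamma]$, the $\theta_e$ being the smoothing parameters of the nodes. Over $U$, the torsor $\mathcal O^*(\alpha)$ restricts to $\mathcal O^*(-\sum a_fy_f)$ on each component. Its fibre at $y_f$ is $(\mathbb T_f^\vee)^{a_f}$. The local equation of a node shows that the gluing at $e$ is multiplication by $\theta_e^{a_f}$; compare \cite[\S2.2]{MW}.

\emph{The orders of the gluing data.} The pullback $J_\Gamma$ of $J$ to $\prod\Mbar_V$ is an extension of $\prod J_V$ by the torus $H=H^1(\Gamma,T)$. Pulling back along $P\to\prod J_V$ gives an $H$-torsor on $P$, and the gluing data give a section of it over $U$. On all of $\fM_V$, the fibre of $\mathcal O^*(\alpha_V)$ at $y_f$ is $(\mathbb T_f^\vee)^{a_f}\otimes\mathcal O^*(h_f)$. The second factor is locally generated by a monomial of order $h_f$. In terms of local generators, the gluing at $e$ is thus a unit times a monomial of order $\ell_ea_f+h_f-h_{f'}$. So the order of the section along the boundary of $P$ is the map $\Phi$ of \eqref{eq:Phi}.

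Choose a fan $\Sigma$ in $H^1(\Gamma,N_\RR)$ as in Lemma~\ref{lem:trop}, for $\lambda=\Phi$. Let $\overline J_\Gamma\supset J_\Gamma$ be the associated $Y_\Sigma$-bundle over $\prod J_V$. Then $U\to J_\Gamma$ extends to $P_\Sigma\to\overline J_\Gamma$. This map is proper because $P\to\prod J_V$ is. Push $[P_\Sigma]$ forward, restrict to $J_\Gamma$, and push on to $J$. The result is $|\Aut\Gamma|\cdot\aj_*[\cS_\Gamma]$, since both cycles are the closure of the cycle defined by $U$.

\emph{The degree.} Over the zero section of $\prod J_V$, the bundle $\overline J_\Gamma$ is trivial, and the zero section of $J_\Gamma$ is the point $1\in Y_\Sigma$. This trivialization lifts $\Phi$ to the log structure over $\prod R_V$. By functoriality of Gysin maps, the number we want is the degree over $Y_\Sigma$ of the cycle $\prod\xi_V\cap[P_\Sigma]$. This degree is its Minkowski weight on the maximal cone containing $\epsilon$.

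Now apply Lemma~\ref{lem:trop}. The class $\prod\xi_V$ is pulled back from $\prod\fM_V$. So a cone $\tau\times\prod\sigma_{\Gamma_V}$ contributes only if $\tau$ is maximal and $\dim\sigma_{\Gamma_V}=\delta_V$ for all $V$. Its coefficient is then $\prod_V\deg(\xi_V\cap[\cS_{\Gamma_V}])$. In particular the answer is $0$ if some $\delta_V$ is negative. If some $\Gamma_V$ violates (2), it has an edge, because $\Gamma$ satisfies (2). The vector of Observation~\ref{obs:slide}, corrected by suitable $\ell_e$, then lies in the kernel of $\Phi$. By induction the remaining terms give \eqref{eq:weight}.
\end{proof}

\begin{thm}\label{thm:corr}
For any $n$ and $g$, the invariant $\GW_g$ is the sum of $\Mult(\Gamma)$ over the admissible curves of genus $g$ and degree $\Delta$ that match $(A_i)$.
\end{thm}
\begin{proof}
Apply Lemma~\ref{lem:trop} to $\fM$ and $\lambda=(h_i)_{i\in I}$. By Observation~\ref{obs:slide}, types violating (2) have $\lambda_*[\sigma_\Gamma]=0$. By Proposition~\ref{prop:glue}, the Minkowski weight of $\ev_*(\xi\cap[\fM_\Sigma])$ is
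\[
\sum_{\Gamma\ \mathrm{admissible}}\frac{\omega(\Gamma)}{|\Aut\Gamma|}\,\lambda_*[\sigma_\Gamma].
\]
By \eqref{eq:RU}, the fan displacement rule \cite{FS} and the projection formula, $\GW_g$ is the tropical intersection number of the preimage of this cycle in $\bigoplus_iN_\RR/\RR a_i$ with the product of the weights of the $\gamma_i$. Passing to recession fans is compatible with tropical intersection products \cite{AHR}, so we may use $\prod A_i$ instead. For general translates this intersection is transverse, and its multiplicities are \eqref{eq:mult}.
\end{proof}

\begin{rmk}
Suppose that $\Gamma$ is not superabundant. Then all $g_V$ and $\delta_V$ vanish, and the vertex weights are multinomial coefficients. The determinants in \eqref{eq:weight} and \eqref{eq:mult} multiply to that of the map $\bigoplus_VN\oplus\ZZ^E\to N^E\oplus\bigoplus_i N/L_i$. This is the lattice index of \cite{MR} times the product of the edge weights. So we recover the multiplicity of \cite{MR}.
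\end{rmk}

\begin{prop}\label{prop:bal}
Suppose that $\delta=1$, and that $m_i\in M_\QQ$ satisfy $m_i(a_i)=0$ and $\sum m_i=0$. Then
\[
\sum_{\Gamma\ \mathrm{admissible}}\frac{\omega(\Gamma)}{|\Aut\Gamma|}\sum_im_i(h_i)=0 .
\]
In particular (W3) holds.
\end{prop}
\begin{proof}
Clear denominators and apply Lemma~\ref{lem:trop} with $L=\ZZ$ and $\lambda=\sum m_i(h_i)$. The two rays of the fan of $\mathbb P^1$ receive the same weight. Inadmissible types drop out as in the previous proof.
\end{proof}

\section{The vertex weights of a threefold}\label{sec:vertex}

In this section $n=3$. Fix a primitive vector $p\in N$. Its nonzero multiples are called \textbf{vertical}, and vectors outside $\RR p$ are called \textbf{oblique}. Let $a\mapsto\bar a$ be the projection to $N/\ZZ p$, and measure sizes with a Euclidean norm on this quotient. Only finitely many sizes occur below any given bound. Let $\nu(\Delta)$ be the number of oblique vectors of $\Delta$.

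By Lemma~\ref{lem:size}, no final vertex of a resolution has larger size than the degree. We call a final vertex \textbf{large} if its size equals that of the degree.

\begin{lem}\label{lem:large}
Consider a resolution of an admissible type $\Gamma$ with $\delta=1$ and degree of positive size. Let $V$ be a large final vertex, and let $V_0$ be the vertex of $\Gamma$ from which it arises.
\begin{enumerate}
\item If $V$ carries all interior markings, then $\Gamma$ is a tree with one edge.
\item Suppose that $V$ carries all interior markings but one, which has exponent $1$ and does not lie on $V_0$. Then either $\Gamma$ is a tree with one edge, or both of the following hold. The oblique vectors of $\Delta_V$ have the same projections as the oblique legs of $\Gamma$. Some final vertex is unmarked, with one vertical flag and one oblique leg of $\Gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
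Put $\Gamma_0=\Gamma$. Let $\Gamma_{j+1}$ be the type substituted for $V_j$, and let $V_{j+1}$ be its vertex from which $V$ arises. Equality holds in Lemma~\ref{lem:size} for every pair $(\Gamma_j,V_j)$. Call a component of $\Gamma_j\setminus V_j$ that contains a vertex a \emph{branch}. By the equality case, a branch either projects to the point $\bar h_{V_j}$, or projects into an open ray issuing from that point. In the first case all its vertices are collinear, and so carry interior markings.

We claim that the closure of a branch of the second kind contains no cycle. Let $\Pi$ be the plane spanned by $p$ and the ray. All slopes of the branch lie in $\Pi$, and hence so do all slopes of the types substituted for its vertices. The flags at $V_j$ leading into the branch are oblique legs of $\Gamma_{j+1}$ with slopes in $\Pi$. By the equality case for $\Gamma_{j+1}$, these legs start in $h_{V_{j+1}}+\Pi$. So the value of $\Phi$ on a cycle in the closure of the branch always lies in $\Pi$. This contradicts $\det\Phi\neq0$.

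Consequently $\Gamma_j$ is a tree whenever $V_j$ carries all its interior markings. A tree with $\delta=1$ has one edge, so (1) follows.

For (2), suppose that $\Gamma$ is not a tree. Branches can be rescaled independently and $\dim\sigma_\Gamma=1$, so there is exactly one branch. By the claim it is of the first kind. It therefore consists of a single vertex $V'$, which carries the remaining marking. An admissible type with collinear degree and one interior marking has one vertex. Hence $\delta_{V'}=0$, and $V'$ has three flags of nonzero slope. Its edges to $V_0$ all point the same way, so there are exactly two of them. Let $f,f'$ be their flags at $V_0$.

By \eqref{eq:rank} we have $\delta_{V_0}=2$. So $\Gamma_1$ is a tree consisting of $V$ and two unmarked trivalent vertices. The summand $\ZZ^E/\Lambda_\Gamma$ maps into $\ZZ p$ under $\Phi$. Since $\det\Phi\ne0$, the vector $\bar h_f-\bar h_{f'}$ must have rank two as a function of the two edge lengths of $\Gamma_1$. Thus the trivalent vertices lie in different branches of $\Gamma_1$, and each carries one of $f,f'$. The third flag of each is an oblique leg of $\Gamma$, with the same projection as the edge coming from $V$.
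\end{proof}

\subsection{The recursion}
Order the stars lexicographically by
\begin{equation}\label{eq:order}
\big(\,|I^\circ|,\ \|\Delta\|,\ \nu(\Delta),\ \text{number of vertical vectors different from }p\,\big).
\end{equation}
There is no infinite descending chain.

\begin{prop}\label{prop:rec}
Let $W$ be any system satisfying (W1) and (W3). Let $\Delta$ be a star with $\delta=0$, with an interior marking, and with an oblique vector $a_1$. Put $b=a_1-p$, and choose $m\in M_\QQ$ with $m(b)=0$ and $m(p)=1$. Let $t$ be the number of vectors of $\Delta$ equal to $p$. Then
\begin{equation}\label{eq:rec}
(t+1)\,[\,|a_1\wedge p|\,]\;W(\Delta)=-\sum_{\substack{j\in I^\partial\setminus\{1\}\\ a_j\ne p}}m(a_j)\,[\,|b\wedge a_j|\,]\;W(\Delta^j)\;-\;Q .
\end{equation}
Here $\Delta^j$ is obtained by replacing $a_1,a_j$ with $p,\ b+a_j$. The term $Q$ is defined as follows. Replace $a_1$ by the two vectors $b$ and $p$, and expand (W3) for the resulting star, with $a_y=b$ and any $x\in I^\circ$, as a sum over resolutions. Then $Q$ is the sum of the terms in which no large final vertex carries all interior markings.

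Every star on the right of \eqref{eq:rec} precedes $\Delta$. Hence (W1)--(W3) determine each $W(\Delta)$ in finitely many steps.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:large}(1), the terms outside $Q$ come from trees with one edge and an unmarked trivalent vertex. The coefficient $m(h_y-h_x)$ vanishes unless that vertex carries $b$. If it carries $b$ and another leg $c$, the coefficient is $m(b+c)=m(c)$. When $b$ and $c$ are parallel this tree is inadmissible, but then $m(c)=0$. The $t+1$ legs with $c=p$ give the left side of \eqref{eq:rec}, and the other legs give the sum.

Each star in $Q$ has fewer interior markings than $\Delta$, or the same markings and smaller size. If $a_j$ is oblique, then $\|\Delta^j\|\le\|\Delta\|$ and $\nu$ drops. If $a_j$ is vertical, the first three entries of \eqref{eq:order} are unchanged and the last one drops. The stars to which the proposition does not apply are covered by (W1) and (W2).
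\end{proof}

\subsection{Cancellation of poles}
The recursion divides by sines. It shows that each $W(\Delta)$ is the Taylor series of a meromorphic function of $u$. To remove the poles we use a second relation, whose leading coefficients are cosines.

\begin{prop}\label{prop:entire}
Every $W(\Delta)$ is an entire function of $u$.
\end{prop}
\begin{proof}
We induct on the first three entries of \eqref{eq:order}. The claim is clear for unmarked stars and for collinear stars. Split $N=(N/\ZZ p)\oplus\ZZ p$. Fix a nonempty set of interior markings with exponents, and nonzero projections $\bar a_1,\dots,\bar a_\nu$ with sum zero. The condition $\delta=0$ fixes the number $K$ of nonzero vectors. We treat simultaneously all the stars
\[
a_j=(\bar a_j,k_j)\quad(j\le\nu),\qquad a_j=(0,k_j)\quad(\nu<j\le K),
\]
and write $W(k)$ for their weights. Set $W(k)=0$ if $\sum k_j\neq0$, or if $k_j=0$ for some $j>\nu$. Let $w_j$ be the divisibility of $\bar a_j$.

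Fix $u_0\in\CC$. Any oblique vector can play the role of $a_1$ in \eqref{eq:rec}. Modulo entire functions, that formula expresses $[w_j]W(k)$ through members of the same family with fewer vertical vectors different from $p$. So the poles at $u_0$ have order at most $K-\nu+1$, uniformly in $k$. There are no poles at $u_0$ if $\sin(w_ju_0/2)\ne0$ for some $j\le\nu$. We may therefore assume that
\[
\sin(w_ju_0/2)=0\quad\text{and}\quad\varepsilon_j:=\cos(w_ju_0/2)=\pm1\qquad\text{for all }j\le\nu .
\]
Suppose that the maximal pole order $\rho$ in the family is positive. Then
\[
F(k)=\prod_{j\le\nu}\varepsilon_j^{k_j}\cdot\lim_{u\to u_0}(u-u_0)^\rho\,W(k)
\]
is a nonzero function on $\ZZ^K$, symmetric in the last $K-\nu$ variables.

Take a star of the same form with one more vertical vector, given by $k\in\ZZ^{K+1}$. Add an interior marking $x'$ with exponent $1$. The result has $\delta=1$. For an old interior marking $x$, Proposition~\ref{prop:bal} gives the vector identity
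\begin{equation}\label{eq:second}
\sum_\Gamma\frac{W(\Gamma)}{|\Aut\Gamma|}\,(h_{x'}-h_x)=0 .
\end{equation}
Only types with $x$ and $x'$ on different vertices contribute. Expand \eqref{eq:second} over resolutions. The final vertex carrying $x'$ does not carry $x$, so its weight is entire by Lemma~\ref{lem:initial} and induction. Any other final vertex has entire weight by induction, unless it is large and carries all the old markings.

In that remaining case Lemma~\ref{lem:large}(2) applies. If $\Gamma$ is not a tree, the term is a weight of our family times an entire function. This function has a factor $[cw_j]$ with $c\ge1$, which vanishes at $u_0$. So the term has a pole of order less than $\rho$.

If $\Gamma$ is a tree, then $x'$ shares its vertex with two legs $a_j,a_l$, where $j<l$. By Lemma~\ref{lem:initial} the term is
\[
u^2\cos\big(|a_j\wedge a_l|\,u/2\big)\;W(\dots,a_j+a_l,\dots)\;(a_j+a_l).
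\]
It is entire if both legs are oblique, because $\nu$ drops. If $j\le\nu<l$, the cosine takes the value $\varepsilon_j^{k_l}$ at $u_0$. If $j>\nu$, it equals $1$.

We have $u_0\neq0$, since the weights are power series. Let $k^{jl}\in\ZZ^K$ be obtained from $k$ by adding $k_l$ to $k_j$ and deleting $k_l$. The two components of the coefficient of $(u-u_0)^{-\rho}$ in \eqref{eq:second} give
\begin{equation}\label{eq:HV}
\sum_{j\le\nu<l}\bar a_j\,F(k^{jl})=0,\qquad\qquad\sum_{j<l,\ l>\nu}(k_j+k_l)\,F(k^{jl})=0 .
\end{equation}
These equations hold for every $k\in\ZZ^{K+1}$. Indeed, all terms vanish if $\sum k_j\ne0$ or if two vertical entries are zero. If exactly one vertical entry is zero, the equations follow from $\sum\bar a_j=0$ and $\sum k_j=0$. By Lemma~\ref{lem:app}, the equations \eqref{eq:HV} force $F=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
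Define vertex weights $\widehat W$ inductively by $W(\Delta)=\sum_\pi c_\pi\widehat W(\Delta_\pi)$. They satisfy (W1), and they are entire by Proposition~\ref{prop:entire}.

Merging interior markings that lie on one vertex does not change the numbers $\delta_V$, admissibility, the automorphism groups or the maps $\Phi$. So resolutions in degree $\Delta_\pi$ correspond to those resolutions in degree $\Delta$ in which each block of $\pi$ lies on a single final vertex. Substitute the definition of $\widehat W$ at every final vertex in (W3). The result is the sum over $\pi$ of $c_\pi$ times the left side of (W3) for $\widehat W$ and $\Delta_\pi$, with $x$ replaced by its block. By induction on $|I^\circ|$, the system $\widehat W$ satisfies (W3).

Make the same substitution in $Z=\sum\Mult(\Gamma)$. A block $B$ is then subject to the transverse tropical intersection $\bigcap_{i\in B}A_i$. Its weights absorb the change of the determinant in \eqref{eq:mult}, and it represents $\prod_{i\in B}\gamma_i$ by \cite{FS,AHR}. Comparing with \eqref{eq:hat} and inducting again, we see that $\widehat Z$ is the tropical count with vertex weights $\widehat W$.

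For a collinear star with interior markings, (W2) shows that $W(\Delta)$ equals the term of the partition with one block. Thus $\widehat W(\Delta)=u^{s+1}$ if there is one interior marking, of exponent $s$, and $\widehat W(\Delta)=0$ if there are several. Unmarked collinear stars never occur as final vertices. Each interior marking occurs exactly once in each term of \eqref{eq:rec}. So that recursion gives
\[
\widehat W(\Delta)\in u^{\sum(s_i+1)}\,\QQ(\sqrt{-1})(q^{1/2})
\]
for all other stars. Every nonzero value of $q^{1/2}$ is attained at some $u\neq0$, and $\widehat W(\Delta)$ is entire. Hence the rational function is a Laurent polynomial. Finally, $\widehat Z$ is a finite rational combination of products of these weights, and each interior marking occurs once in each product.
\end{proof}

\section{Applications: lines in $\mathbb P^3$, and other dimensions}

\subsection{Lines in $\mathbb P^3$}\label{sec:lines}
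Let $e_1,e_2,p$ be a basis of $N$. Every star in this subsection whose weight we compute has one interior marking $x$, with exponent $2$. By Theorem~\ref{thm:main}, the left side of \eqref{eq:lines} is $u^{-3}W_1$, where $W_1=W(e_1,e_2,p,-e_1-e_2-p)$.

We first compute the planar weight $W_0=W(e_2,p,p,-e_2-2p)$. Apply \eqref{eq:rec} with $a_1=e_2$. A planar type with a cycle has $\det\Phi=0$, so $Q=0$. Using (W2) we get $3[1]W_0=3[3]u^3$, that is,
\[
W_0=u^3\,\frac{1+2\cos u}{3}.
\]
This agrees with \cite{BS,KSU}.

For $W_1$ take $a_1=-e_1-e_2-p$ and $m(e_1)=m(e_2)=-1$. The relation has legs $b,e_1,e_2,p,p$. Its curves project to a tropical line in the plane, so all oblique edges are bridges, and at most one vertex over any point has oblique flags. A cycle must therefore pass through a collinear vertex, which carries $x$. The only such type of nonzero weight has a vertex with legs $x,p,p$, joined by two edges to a vertex with legs $b,e_1,e_2$. It has two automorphisms, and $m(h_y-h_x)=-1$.

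For general $\epsilon$, exactly one type can be substituted for the second vertex. It is a tree with the two vertical flags over different rays of the line. It has $|\det\Phi|=1$ and weight $[1]^3$. So $Q=-\frac12u^3[1]^3$, and \eqref{eq:rec} reads
\[
2[1]\,W_1=2[1]\,W_0+\tfrac12u^3[1]^3 .
\]
Since $[1]^2=2-2\cos u$, we obtain $W_1=u^3(5+\cos u)/6$. This proves \eqref{eq:lines}.

\subsection{Other dimensions}\label{sec:other}

\begin{thm}
Let $n\ge2$. A finite tropical recursion expresses every $\langle\Delta\rangle_g$ as a polynomial, with rational coefficients, in the weights of unmarked stars and of collinear stars in genus at most $g$. Moreover:
\begin{enumerate}
\item For $n\ge3$, collinear stars have weight zero in positive genus.
\item For $n=2$, the only unmarked vertices that occur are trivalent of genus zero, with weight $1$. A collinear star $(k_ip)_{i\in I}$, with $p$ primitive, has weight $(-1)^g\int\lambda_g\,\mathrm{DR}_g(k)\prod\psi_i^{s_i}$.
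\item For $n\ge3$, an unmarked star with $\delta=0$ in genus one has $n$ vectors and weight $-w^2/24$, where $w$ is the divisibility of $a_1\wedge\dots\wedge a_{n-1}$.
\end{enumerate}
\end{thm}
\begin{proof}
Fix a primitive $p$. Induct on $g$, then on $|I^\circ|$, then on the number of nonzero vectors different from $p$. Apply Proposition~\ref{prop:bal} in genus $g$, with $b$ and $m$ as in Proposition~\ref{prop:rec}. If a final vertex has genus $g$ and carries all interior markings, then $\Gamma$ is a tree whose other vertex is trivalent of genus zero. Hence
\[
(t+1)\langle\Delta\rangle_g+\sum_jm(a_j)\langle\Delta^j\rangle_g
\]
is a polynomial in weights of smaller genus or with fewer interior markings. Each $\Delta^j$ has fewer vectors different from $p$. This proves the first claim.

Claims (1) and (2) follow from \eqref{eq:excess}, together with the formula $\delta=|I|-3+g$ for an unmarked star when $n=2$. In (3) the star lies in a hyperplane, so \eqref{eq:excess} gives a factor $-\lambda_1$. The class $\lambda_1$ is $\frac1{24}$ of the fibre over a fixed smooth elliptic curve $C$. This fibre is birational to $C^{n-1}$. On it the Abel--Jacobi map is the endomorphism given by the matrix $(a_1,\dots,a_{n-1})$, which has degree $w^2$.
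\end{proof}

\appendix
\section{A functional equation without solutions}

\begin{lem}\label{lem:app}
Let $1\le\nu\le K$, and let $\bar a_1,\dots,\bar a_\nu$ be vectors with $\bar a_1\ne0$. Let $F\colon\ZZ^K\to\CC$ be symmetric in the last $K-\nu$ variables and satisfy \eqref{eq:HV} for all $k\in\ZZ^{K+1}$. Then $F=0$.
\end{lem}

No growth condition on $F$ is assumed. We first localize to reduce to polynomial solutions, and then rule those out.

\begin{proof}
\emph{Localization.} The functions on $\ZZ^K$ form a module over $\CC[z_1^{\pm1},\dots,z_K^{\pm1}]$, where $z_j$ shifts $k_j$ by $1$. Letting $-z_j\partial/\partial z_j$ act as multiplication by $k_j$ makes this a module over the differential operators on the torus. The support of $F$ is the zero locus of its annihilator in the Laurent polynomial ring. Suppose that it is nonempty.

For an irreducible component $S$ of the support, let $B=\{j:z_j=z_1\text{ on }S\}$. Choose $S$ of maximal dimension and, subject to this, with $|B|$ maximal. By symmetry we may assume that the elements of $B$ greater than $\nu$ are the last indices. Put $B^+=B\cup\{K+1\}$. Let $\eta$ be the generic point of the copy of $S$ given by $z_{K+1}=z_1$ in the torus of dimension $K+1$.

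The support of the function $F^{jl}(k)=F(k^{jl})$ is the copy of the support of $F$ in the diagonal $z_j=z_l$. If it contains $\eta$, then $j$ and $l$ are both in $B^+$ or both outside it. In the second case, deleting the coordinate $l$ gives a component of the support of $F$ of maximal dimension on which $|B|+1$ coordinates equal $z_1$. This is excluded by the choice of $S$. So at $\eta$ only the terms of \eqref{eq:HV} with $j,l\in B^+$ survive.

\emph{Reduction to polynomials.} The germ of $F$ at the generic point of $S$ is nonzero. It is killed by a power of the ideal $\mathfrak a=(z_j-z_1:j\in B)$. Let $\mathcal E$ be the space of germs killed by $\mathfrak a$ itself. These are the germs of functions that depend on $(k_j)_{j\in B}$ only through $\Theta=\sum_{j\in B}k_j$.

Kashiwara's lemma \cite[Thm.~1.6.1]{HTT} says that the $\mathfrak a$-power torsion of a $\mathcal D$-module is freely generated from the part killed by $\mathfrak a$ by the transverse derivatives. So the germ of $F$ is uniquely a polynomial $G$ in the variables $k_j$, $j\in B\setminus\{1\}$, with coefficients in $\mathcal E$. By uniqueness, $G$ is symmetric in the variables with $j>\nu$.

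The same description holds at $\eta$, with $B^+$ in place of $B$ and with the same $\mathcal E$. The germ of $F^{jl}$ is $G(k^{jl})$. Thus \eqref{eq:HV}, restricted to $j,l\in B^+$, holds for $G$ as a polynomial identity, in which
\[
k_1=\Theta-\sum_{j\in B^+\setminus\{1\}}k_j
\]
and $\Theta$ acts on the coefficients. Take the top homogeneous part of $G$, and apply a linear functional on $\mathcal E$ that does not kill it. We obtain a nonzero polynomial $G_0$ with complex coefficients that satisfies the same identities with $\Theta=0$.

\emph{There is no polynomial solution.} Send a monomial $\prod k_j^{d_j}$ to $\prod_{j\le\nu}\varphi_j^{(d_j)}\prod_{j>\nu}v^{(d_j)}$. This is a monomial in the derivatives of functions $v$ and $\varphi_j$ of one variable. The map is injective on polynomials that are symmetric in the variables with $j>\nu$. So the image $\widetilde G$ of $G_0$ is nonzero.

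If $B$ contains no index $j$ with $1<j\le\nu$, the first identity in \eqref{eq:HV} becomes $\bar a_1v\widetilde G=0$, up to a positive factor. This is absurd. Hence every monomial of $\widetilde G$ contains a factor $\varphi_j^{(d)}$.

Let $r$ be the number of elements of $B^+$ greater than $\nu$. In the second identity, the terms with $1<j\le\nu$ give $r$ times the derivation induced by $\varphi_j\mapsto(v\varphi_j)'$, applied to $\widetilde G$. The terms with $j>\nu$ give $r$ times the derivation induced by $v\mapsto vv'$. The terms with $j=1$ give $-rv\widetilde G'$. Therefore $\mathsf D\widetilde G=0$, where $\mathsf D$ is the derivation with
\[
\mathsf Dv^{(d)}=(vv')^{(d)}-v\,v^{(d+1)},\qquad
\mathsf D\varphi_j^{(d)}=(v\varphi_j)^{(d+1)}-v\,\varphi_j^{(d+1)} .
\]
We have $\mathsf Dv=0$ and $\mathsf Dv'=(v')^2$. Up to terms not involving $v'$, we also have
\[
\mathsf Dv^{(d)}=(d+1)\,v'\,v^{(d)}\quad(d\ge2),\qquad
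\mathsf D\varphi_j^{(d)}=(d+1)\,v'\,\varphi_j^{(d)}\quad(d\ge0).
\]
So $\mathsf D$ multiplies each monomial of $\widetilde G$ by a strictly positive multiple of $v'$, up to terms whose degree in $v'$ is not raised. The monomials of highest degree in $v'$ show that $\mathsf D\widetilde G\ne0$. This is a contradiction.
\end{proof}

\end{document}
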